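\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{mathtools,amssymb,amsthm}
\usepackage[parfill]{parskip}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{question}[thm]{Question}
\newtheorem{definition}[thm]{Definition}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\DeclareMathOperator*{\E}{\mathbb{E}}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\supp}{supp}
\newcommand{\1}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Cert}{\mathsf{C}^1_{\oplus}}
\newcommand{\Nd}{\mathsf{N}}

\title{Nondeterministic Lifting for XOR Functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct, for every $\eps>0$, total functions $f:\F_2^n\to\{0,1\}$ such that $f(x+y)$ has polylogarithmic nondeterministic communication complexity, while $f$ has parity $1$-certificate complexity at least $n^{1-\eps}$. Thus the lifting theorem of Hatami, Hosseini, and Lovett for deterministic protocols has no nondeterministic counterpart. A second construction has communication complexity $O(\log n)$, although $2^{n^{1/2-o(1)}}$ affine subspaces are needed to write $f^{-1}(1)$ as a union.

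We also prove that nondeterministic lifting does hold, with polynomial bounds, for three or more players. This settles the question for every number of players.
\end{abstract}

\section{Introduction}

An \emph{XOR function} is a communication problem of the form $(x,y)\mapsto f(x+y)$, where $f:\F_2^n\to\{0,1\}$. A \emph{parity certificate} for an input $z\in f^{-1}(1)$ is an affine subspace which contains $z$ and is contained in $f^{-1}(1)$. We write $\Cert(f)$ for the least $c$ such that every $z\in f^{-1}(1)$ has a parity certificate of codimension at most $c$. We write $\Nd_2(f)$ for the nondeterministic communication complexity of $f(x+y)$. This is the logarithm of the least number of rectangles $A\times B$ whose union is $\{(x,y):f(x+y)=1\}$. Logarithms are to base $2$, and we always assume that $f$ is not identically zero.

Two players can check a linear equation in $x+y$ by sending one bit each, and this leads to the bound $\Nd_2(f)\le O(\Cert(f)\log n)$ (see Proposition~\ref{easy}). The \emph{nondeterministic lifting problem} asks for a converse: is $\Cert(f)$ at most a polynomial in $\Nd_2(f)$ and $\log n$? We show that it is not.

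\begin{thm}\label{width}
Fix an integer $t\ge1$ and $\eps>0$. For infinitely many $n$ there is an explicit function $f:\F_2^n\to\{0,1\}$ with
$$\Nd_2(f)\le O_{t,\eps}\big((\log n)^t\big)\qquad\text{and}\qquad \Cert(f)\ge n^{1-\frac1{t+1}-\eps}.$$
\end{thm}

Every function has $\Cert(f)\le n$, so polylogarithmic communication is compatible with almost the largest possible certificate complexity.

The comparison between XOR functions and parity queries goes back to Montanaro and Osborne \cite{mo} and to Zhang and Shi \cite{zs}. The latter introduced parity certificates and considered both deterministic and nondeterministic protocols. The deterministic question has a positive answer. Yao \cite{yao} showed that a deterministic protocol for four players can be simulated by a parity decision tree of polynomially related depth, and Hatami, Hosseini, and Lovett \cite{hhl} proved the same for two players. Their theorem implies that $f$ has short parity certificates whenever \emph{both} $f$ and $1-f$ have efficient nondeterministic protocols. For a hypothesis on $f$ alone, we know of no earlier lifting theorem and no earlier superpolynomial separation. See \cite{klmy} for a survey of the area, and Appendix~\ref{comparison} for the origins of the techniques that we use.

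After Theorem~\ref{width}, one could still hope for a weaker form of lifting which counts the certificates and ignores their codimension. Our second result rules this out.

\begin{thm}\label{size}
For infinitely many $n$ there is a function $f:\F_2^n\to\{0,1\}$ with $\Nd_2(f)\le O(\log n)$, such that any family of affine subspaces whose union is $f^{-1}(1)$ has size at least
$$2^{\Omega(\sqrt n/(\log n)^3)}.$$
\end{thm}

The situation changes when we add a player. Let $\Nd_k(f)$ denote the nondeterministic complexity of $f(x_1+\cdots+x_k)$ when player $i$ sees only $x_i$. It is defined as before, with boxes $A_1\times\cdots\times A_k$ in place of rectangles.

\begin{thm}\label{three}
For every $f:\F_2^n\to\{0,1\}$ and every $k\ge3$,
$$\Cert(f)\le O\big((\Nd_k(f)+1)^9\big).$$
\end{thm}

In particular, the functions in Theorem~\ref{width} with $t=1$ and $\eps<1/2$ have $\Nd_2(f)\le O(\log n)$ and $\Nd_3(f)\ge n^{\Omega(1)}$.

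\subsection{A structural result for threefold sumsets}

Kelley and Meka \cite{km} showed that if $A\subseteq\F_2^n$ has density $2^{-d}$, then $A+A+A$ contains some affine subspace of codimension $O(d^9)$. A certificate has to pass through a prescribed point, so we need the following version.

\begin{thm}[A subspace through every popular sum]\label{popular}
Let $A,B,C\subseteq\F_2^n$ and $d\ge1$. Suppose that $z$ has at least $2^{-d}|\F_2^n|^2$ representations $z=a+b+c$ with $(a,b,c)\in A\times B\times C$. Then
$$z+V\subseteq A+B+C$$
for some linear subspace $V$ of codimension $O(d^9)$.
\end{thm}

\begin{proof}[Proof of Theorem~\ref{three} from Theorem~\ref{popular}]
Fixing $x_4=\cdots=x_k=0$ shows that $\Nd_3(f)\le\Nd_k(f)$, so we may take $k=3$. Let $f(z)=1$. The $|\F_2^n|^2$ triples with sum $z$ are covered by $2^{\Nd_3(f)}$ boxes, and one of these boxes, $A\times B\times C$, contains at least a $2^{-\Nd_3(f)}$ fraction of them. Since $A+B+C\subseteq f^{-1}(1)$, Theorem~\ref{popular} gives a certificate for $z$.
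\end{proof}

\section{Technical introduction}

Let $S=f^{-1}(1)$. The averaging argument just given also applies to two players. It shows that for each $z\in S$ there is a sumset $A+B\subseteq S$ in which $z$ is \emph{popular}, meaning that $z$ has at least $2^{-\Nd_2(f)}|\F_2^n|$ representations. This leads to the following question.

\begin{question}
Suppose that every point of $S$ is a popular element of a sumset contained in $S$. Must every point of $S$ lie in a large affine subspace contained in $S$?
\end{question}

It is well known that a single sumset of dense sets need not contain a large subspace. The standard examples are the niveau sets of Ruzsa \cite{ruzsa}; see also \cite{green}. However, we cannot take $S$ to be such a sumset, because its boundary points have very few representations. The main difficulty is to make \emph{every} point of $S$ popular. We do this in two different ways.

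\subsection{Popularity from low degree}

Fix vectors $a_1,\dots,a_n\in\F_p^D$, where $p$ is an odd prime. Let $f(z)=1$ if the vectors $a_i$ with $z_i=1$ can be split into two groups with equal sums. The players can test a random splitting by comparing two elements of $\F_p^D$. The indicator of success is a polynomial of degree at most $(p-1)D$ in the random bits. So if any splitting succeeds, then a $2^{-(p-1)D}$ fraction of them do.

A parity certificate, on the other hand, is an object of characteristic $2$. From a certificate for $z=0$ we extract a binary matrix of low rank whose zero pattern is dictated by the vectors $a_i$. We choose the $a_i$ from a Frankl--Wilson set system, for which no such matrix exists.

\subsection{Popularity from local checks}

For Theorem~\ref{size} we keep the niveau sets and remove their boundary. Niveau sets let the players certify that a string $w$ does not have small weight, provided that its weight is in fact large. We attach to $w$ a flow modulo an odd number $q$ on an expander. The flow serves as a locally checkable proof that $|w|\equiv r\pmod q$. An input of intermediate weight then fails a local check, and this failure is easy to certify.

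It remains to show that the flow does not help a parity certificate. A parity which reads many edges is almost unbiased on a random flow. The remaining parities together read few edges, and by expansion these cut off only a few vertices.

\subsection{Spreadness from singular vectors}

For Theorem~\ref{popular} we use the notion of spreadness from \cite{km}.

\begin{definition}[Spreadness]
Let $U$ be an affine space over $\F_2$. A function $F:U\to\R_{\ge0}$ is $(\gamma,r)$-spread if
$$\E_{x\in W}F(x)\le\gamma\E_{x\in U}F(x)$$
for every affine subspace $W\subseteq U$ of codimension at most $r$ in $U$. A set is spread if its indicator function is.
\end{definition}

By the theorem of Kelley and Meka, the sum of two dense spread sets and a third dense set is the whole space. So we look for three cosets of one subspace, with sum containing $z$, on which $A$ and $B$ have spread parts and $C$ is dense. A density increment for $A$ could lead to a coset where $B$ or $C$ is lost. We therefore increment a different quantity, the operator norm of the matrix which records the representations of $z$. When this norm cannot be increased further, the squares of both top singular vectors are spread.

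Section~\ref{prelims} collects the facts that we quote. Sections~\ref{sec:width}, \ref{sec:size}, and \ref{sec:popular} prove Theorems~\ref{width}, \ref{size}, and \ref{popular}, and they can be read independently.

\section{Preliminaries}\label{prelims}

\subsection{Polynomials, ranks, and covers}

We write $|z|$ for the Hamming weight of $z$. We use three standard facts.

\begin{itemize}
\item[(F1)] A polynomial of degree at most $e$ over any field, if it does not vanish on all of $\{0,1\}^n$, is nonzero on at least a $2^{-e}$ fraction of $\{0,1\}^n$. To see this, make it multilinear and pick a monomial of top degree. Every assignment to the variables outside this monomial leaves a nonzero multilinear polynomial.
\item[(F2)] The rank of the entrywise product of two matrices is at most the product of their ranks.
\item[(F3)] Let $\Omega\subseteq\F_2^n\times\F_2^n$, and suppose that a random subset of $\Omega$ contains each point of $\Omega$ with probability at least $\delta$. Then some $\lceil2n/\delta\rceil$ of its outcomes cover $\Omega$. Indeed, that many independent samples miss a given point with probability at most $e^{-2n}<4^{-n}$.
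\end{itemize}

For completeness we prove the easy direction of lifting.

\begin{prop}[Protocols from certificates]\label{easy}
Let $c=\Cert(f)$. Then $f^{-1}(1)$ is a union of at most $(n+1)^c$ affine subspaces of codimension at most $c$, and
$$\Nd_k(f)\le c\log(n+1)+(k-1)c.$$
\end{prop}

\begin{proof}
Take a minimal cover of $f^{-1}(1)$ by certificates of codimension at most $c$. Each member has a point which lies in no other member, so their indicator functions are linearly independent over $\F_2$. These functions are polynomials of degree at most $c$, so there are at most $(n+1)^c$ of them. For a member $\{z:Lz=v\}$, the tuples with $L(x_1+\cdots+x_k)=v$ split into at most $2^{(k-1)c}$ boxes according to the values $Lx_i$.
\end{proof}

\subsection{Codes and expanders}

Let $\Gamma\subseteq\F_2^{\mathcal B}$ be a linear subspace. For $I\subseteq\mathcal B$, let $\rho(I)$ be the dimension of the projection of $\Gamma$ to the coordinates in $I$. We call $I$ an \emph{information set} if this projection is a bijection from $\Gamma$ to $\F_2^I$. The information sets are the bases of the matroid with rank function $\rho$.

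\begin{thm}[Base packing, Edmonds \cite{edmonds}]\label{packing}
Let $L\ge1$ be an integer. If $|J|\ge L\big(\rho(\mathcal B)-\rho(\mathcal B\setminus J)\big)$ for all $J\subseteq\mathcal B$, then $\Gamma$ has $L$ pairwise disjoint information sets.
\end{thm}

\begin{thm}[Enomoto, Frankl, Ito, and Nomura \cite{efin}]\label{efin}
A binary linear code of length $4j$ and dimension greater than $2j$ contains a word of weight exactly $2j$.
\end{thm}

We also use the existence, for every large $m$, of a loopless multigraph on $m$ vertices with degrees $O(1)$ in which every set $S$ of at most $m/2$ vertices has at least $|S|$ edges leaving it (see \cite{hlw}). We call such a graph an \emph{expander}.

\subsection{Sums of spread sets}

\begin{thm}[Kelley and Meka {\cite[Proposition 2.16]{km}}]\label{km}
There are absolute constants $\eps_0\in(0,1/4]$ and $C_0\ge1$ with the following property. Let $d\ge1$, and let $r\ge C_0d^8$ be an integer. If $A,B\subseteq\F_2^n$ have density at least $2^{-d}$ and are both $(1+\eps_0,r)$-spread, then
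$$|A+B|\ge(1-4^{-d})\,|\F_2^n|.$$
In particular, $A+B+C=\F_2^n$ for every $C$ of density at least $2^{-d}$.
\end{thm}

The cited proposition, applied with exponent $d$ and a small enough $\eps_0$, says that the convolution of the normalized indicators of $A$ and $B$ is within $1/4$ of the constant $1$ in the $L^d$ norm. The form above follows by Markov's inequality.

\section{Proof of Theorem~\ref{width}, and signed sums}\label{sec:width}

\subsection{A protocol for signed sums}

\begin{definition}[Signed-sum function]
Let $p$ be an odd prime and $a_1,\dots,a_n\in\F_p^D$. The associated signed-sum function $f:\F_2^n\to\{0,1\}$ has $f(z)=1$ if and only if there are signs $\sigma_i\in\{\pm1\}$ with
$$\sum_{i\in\supp z}\sigma_ia_i=0.$$
In particular, $f(0)=1$.
\end{definition}

\begin{lem}[Signed sums are easy to communicate]\label{protocol}
Every signed-sum function has
$$\Nd_2(f)\le(p-1+\log p)D+\log(2n).$$
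\end{lem}

\begin{proof}
Let $h(x):=\sum_{i\in\supp x}a_i$. For $s\in\F_2^n$, let
$$R_s:=\{(x,y):h(x+s)=h(y+s)\}.$$
This is a union of at most $p^D$ rectangles. Fix $(x,y)$, and put $z=x+y$ and $\xi=x+s$. Reading the coordinates of $\xi$ as elements of $\{0,1\}\subseteq\F_p$, we have
\begin{equation}\label{signed}
h(x+s)-h(y+s)=\sum_{i\in\supp z}(2\xi_i-1)a_i.
\end{equation}
So $(x,y)\in R_s$ implies $f(z)=1$.

Conversely, suppose that $f(z)=1$. Let $\Lambda_1(\xi),\dots,\Lambda_D(\xi)$ be the coordinates of the right side of \eqref{signed}. They are affine functions of $\xi$. The event $(x,y)\in R_s$ has indicator
$$\prod_{j=1}^D\big(1-\Lambda_j(\xi)^{p-1}\big),$$
which has degree at most $(p-1)D$ and is nonzero for some $\xi\in\{0,1\}^n$. By (F1), the event has probability at least $2^{-(p-1)D}$ for uniformly random $s$. By (F3), some $2n\cdot2^{(p-1)D}$ of the sets $R_s$ cover all pairs with $f(x+y)=1$.
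\end{proof}

\subsection{A rank bound for certificates}

\begin{lem}[From certificates to ranks]\label{rank}
Let $f$ be the signed-sum function of $a_1,\dots,a_n$. Consider
\begin{itemize}
\item linear functionals $\lambda_1,\dots,\lambda_n$ on $\F_p^D$ with $\lambda_i(a_i)\ne0$ for all $i$, and
\item a matrix $M\in\F_2^{n\times n}$ with $M_{ii}=1$ for all $i$.
\end{itemize}
Suppose that for all $i\ne j$, we have $\lambda_i(a_j)=0$ or $M_{ij}=0$. Then
$$\Cert(f)\ge\frac{n}{\operatorname{rank}_{\F_2}M}.$$
\end{lem}

\begin{proof}
Let $V$ be a certificate for $0$, that is, a linear subspace contained in $f^{-1}(1)$. Let
$$S_i:=\{j:\lambda_i(a_j)\ne0\},$$
and note that $i\in S_i$. If $\supp z\cap S_i=\{i\}$, then $\lambda_i$ maps every signed sum over $\supp z$ to $\pm\lambda_i(a_i)\ne0$, and so $f(z)=0$. Hence the projection of $V$ to $\F_2^{S_i}$ does not contain the unit vector at $i$. By duality there is a vector $\gamma_i\in V^\perp$ which is supported on $S_i$ and has $\gamma_i(i)=1$.

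Let $\Gamma$ be the matrix with rows $\gamma_1,\dots,\gamma_n$. Its rank is at most $\codim V$. For $i\ne j$ we have $\Gamma_{ij}=0$ or $M_{ij}=0$. So the entrywise product of $\Gamma$ and $M$ is the identity matrix, and (F2) gives $n\le\codim V\cdot\operatorname{rank}M$.
\end{proof}

\subsection{Choosing the vectors}

\begin{proof}[Proof of Theorem~\ref{width}]
Fix an odd prime $p>t$ and an integer $K$ which is large in terms of $t$ and $\eps$. Let $Q$ be a large power of $2$, and set
$$s:=(t+1)Q-1,\qquad u:=Ks,\qquad n:=\binom us.$$
Since $n\ge K^s$, we have $u\le K\log n$. We index the $n$ coordinates by the $s$-element sets $X\subseteq[u]$. Let
$$a_X:=\big(\1[I\subseteq X]\big)_{I\subseteq[u],\ |I|\le t}\in\F_p^D,\qquad D\le(u+1)^t,$$
and let $f$ be the associated signed-sum function. Lemma~\ref{protocol} gives $\Nd_2(f)\le O_{t,\eps}((\log n)^t)$.

For the lower bound, define
$$g(j):=\prod_{i=1}^t(j-s+iQ)\bmod p.$$
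For fixed $X$, the value $g(|X\cap Y|)$ is a polynomial of degree at most $t$ in the indicator vector of $Y$. So there is a linear functional $\lambda_X$ with $\lambda_X(a_Y)=g(|X\cap Y|)$ for all $Y$. We have $\lambda_X(a_X)=t!\,Q^t\ne0$ in $\F_p$.

Next define
$$M_{XY}:=\binom{|X\cap Y|}{Q-1}\bmod2.$$
This entry counts the $(Q-1)$-element sets contained in both $X$ and $Y$, so $M$ has rank at most $\binom u{Q-1}$. By Lucas' theorem, $M_{XY}=1$ exactly when $|X\cap Y|\equiv-1\pmod Q$. This holds for $X=Y$. If it holds for $X\ne Y$, then $|X\cap Y|=s-iQ$ for some $1\le i\le t$, and hence $\lambda_X(a_Y)=0$.

Lemma~\ref{rank} now gives $\Cert(f)\ge n/\binom u{Q-1}$. Finally,
$$\frac{\log\binom u{Q-1}}{\log n}\le\frac{Q\log(eK(t+1))}{((t+1)Q-1)\log K}\le\frac1{t+1}+\eps$$
when $K$ and $Q$ are large enough.
\end{proof}

\section{Proof of Theorem~\ref{size}, and flows on expanders}\label{sec:size}

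\subsection{The function and its protocol}

Let $\ell$ be a large integer, and set
$$q:=2^\ell-1,\qquad r:=\lfloor\sqrt{q\ell}\rfloor,\qquad m:=4q+r.$$
Let $([m],E)$ be an expander. Orient its edges arbitrarily, and replace each edge by three parallel \emph{arcs}, one in each of three \emph{layers}. An input $z=(w,\phi)$ consists of
\begin{itemize}
\item a bit $w_v$ for each vertex $v$, and
\item an $\ell$-bit string $\phi_\alpha$ for each arc $\alpha$, which we read as a binary integer modulo $q$.
\end{itemize}
Thus $n=m+3\ell|E|=\Theta(q\ell)$, so that $r=\Theta(\sqrt n)$ and $\ell=\Theta(\log n)$. Every element of $\Z_q$ is represented by exactly one \emph{nonzero} string. Whenever we specify $\phi_\alpha$ as an element of $\Z_q$, we mean that string.

Let $\partial\phi(v)\in\Z_q$ be the sum of $\phi$ over the arcs leaving $v$, minus the sum over the arcs entering $v$. We call $(w,\phi)$ \emph{balanced} if
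\begin{equation}\label{balance}
\partial\phi(v)\equiv w_v-r\cdot\1[v=1]\pmod q\qquad\text{for all }v\in[m].
\end{equation}
Summing over $v$ shows that a balanced input has $|w|\equiv r\pmod q$. We define $f$ by
$$f(w,\phi)=0\iff(w,\phi)\text{ is balanced and }|w|=r.$$

We will use the following estimate twice. If $q\le h\le m$ and $|2j-h|\le r+3$, then
\begin{equation}\label{binomial}
2^{-h}\binom hj\ge\frac{2^{-(2j-h)^2/h}}{h+1}\ge\frac{4^{-\ell}}{m+1}.
\end{equation}
It follows from $\binom hj\ge2^{hH(j/h)}/(h+1)$ and the bound $H(x)\ge4x(1-x)$ for the binary entropy.

\begin{lem}\label{flow-protocol}
We have $\Nd_2(f)\le O(\log n)$.
\end{lem}

\begin{proof}
Each equation in \eqref{balance} involves $O(\ell)$ bits of the input. By fixing these bits in both $x$ and $y$, we can write the set of pairs with $x+y$ unbalanced as a union of $m2^{O(\ell)}$ rectangles.

Let $x',y'\in\F_2^m$ denote the vertex bits of $x$ and $y$, and let $w=x'+y'$. The remaining pairs with $f(x+y)=1$ have $|w|\ge q$. For $s\in\F_2^m$, consider the rectangle
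$$R_s:=\Big\{x:|x'+s|<\frac{m-r}2\Big\}\times\Big\{y:|y'+s|>\frac{m+r}2\Big\}.$$
On $R_s$ we have $|w|>r$, and so $f(x+y)=1$. Now fix a pair with $|w|\ge q$, and choose $s$ uniformly at random. For $b\in\{0,1\}$, let
$$\Sigma_b:=\sum_{v\,:\,w_v=b}(-1)^{x'_v+s_v}.$$
These two sums are independent. The pair lies in $R_s$ exactly when $\Sigma_1>r+|\Sigma_0|$. The event $|\Sigma_0|\le1$ has probability at least $1/(m+1)$. By \eqref{binomial}, the event $\Sigma_1\in\{r+2,r+3\}$ has probability at least $4^{-\ell}/(m+1)$. So the pair lies in $R_s$ with probability $n^{-O(1)}$, and by the argument of (F3), $n^{O(1)}$ of these rectangles cover all such pairs.
\end{proof}

\subsection{Parities of a random flow}

For $F\subseteq E$, let $\mathcal B_F$ be the set of input coordinates which belong to the arcs over $E\setminus F$. Set
$$\theta:=2^{-1/(6\ell)}.$$

\begin{lem}[Long parities are nearly unbiased]\label{bias}
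Let $F\subseteq E$. Let $\phi$ be uniformly random among the $\Z_q$-valued functions on the arcs over $E\setminus F$ which have a prescribed attainable value of $\partial\phi$. Then for every $\eta\in\F_2^{\mathcal B_F}$,
$$\big|\E(-1)^{\eta\cdot\phi}\big|\le\theta^{|\eta|}.$$
\end{lem}

\begin{proof}
Write $(-1)^{\eta\cdot\phi}=\prod_\alpha\psi_\alpha(\phi_\alpha)$, where $\psi_\alpha:\Z_q\to\{\pm1\}$ is the factor coming from the bits of arc $\alpha$. Call $\alpha$ \emph{active} if $\eta$ is nonzero on these bits. Expand
$$\psi_\alpha(x)=\sum_{\tau\in\Z_q}\widehat\psi_\alpha(\tau)e^{2\pi i\tau x/q},\qquad\sum_\tau|\widehat\psi_\alpha(\tau)|^2=1.$$
We claim that an active arc has $|\widehat\psi_\alpha(\tau)|\le2^{-1/2}$ for all $\tau$. For $\tau=0$, the mean of a nontrivial parity over the nonzero strings is $-1/q$. For $\tau\ne0$, the frequencies $\tau$ and $-\tau$ are distinct since $q$ is odd, and their coefficients have equal modulus since $\psi_\alpha$ is real.

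The vector $\phi$ is uniform on a coset of $\ker\partial$. The annihilator of $\ker\partial$ is the group $\mathcal T$ of vectors of the form $\tau_\alpha=\pi(\text{tail of }\alpha)-\pi(\text{head of }\alpha)$, where $\pi:[m]\to\Z_q$. Hence
$$\big|\E(-1)^{\eta\cdot\phi}\big|\le\sum_{\tau\in\mathcal T}\prod_\alpha|\widehat\psi_\alpha(\tau_\alpha)|.$$
Some layer contains at least $|\eta|/(3\ell)$ active arcs, and the factors from this layer multiply to at most $\theta^{|\eta|}$. Let $T_1$ and $T_2$ be copies of a spanning forest of $([m],E\setminus F)$ in the other two layers. An element of $\mathcal T$ is determined by its restriction to $T_1$, and also by its restriction to $T_2$. We bound all remaining factors by $1$ and apply Cauchy--Schwarz:
$$\sum_{\tau\in\mathcal T}\prod_{\alpha\in T_1\cup T_2}|\widehat\psi_\alpha(\tau_\alpha)|\le\prod_{i=1}^2\Big(\prod_{\alpha\in T_i}\sum_{\tau\in\Z_q}|\widehat\psi_\alpha(\tau)|^2\Big)^{1/2}=1.\qedhere$$
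\end{proof}

\subsection{Inputs with no short certificate}

We call a balanced input \emph{hard} if $|w|=2q+r$. Hard inputs have $f=1$. Set
$$L:=6\ell^2,\qquad\kappa:=\Big\lfloor\frac r{10\ell^2}\Big\rfloor,$$
so that $L\kappa+2\kappa+2\le r$ for large $\ell$.

\begin{lem}[Zero sums of an exact size]\label{zero-sum}
Any sequence of at least $2q+2\kappa+2$ vectors in $\F_2^\kappa$ has a subsequence of length exactly $2q$ with sum zero.
\end{lem}

\begin{proof}
By linear dependence in $\F_2^{\kappa+1}$, any $\kappa+2$ of the vectors contain a nonempty zero-sum subsequence of even length. Remove such subsequences one at a time, for as long as the number $2j$ of vectors that we still need exceeds $2\kappa+2$. When we stop, we have $\kappa<2j\le2\kappa+2$, and at least $2j+2\kappa+2\ge4j$ vectors remain. The linear dependencies among $4j$ of them form a code of dimension at least $4j-\kappa>2j$. By Theorem~\ref{efin}, one of these dependencies has weight exactly $2j$.
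\end{proof}

\begin{prop}[Hard inputs need long certificates]\label{hard}
Every affine subspace of codimension at most $\kappa$ which contains a hard input also contains a zero of $f$.
\end{prop}

\begin{proof}
Let the subspace be $z^*+\Gamma^\perp$, where $z^*=(w^*,\phi^*)$ is hard and $\dim\Gamma\le\kappa$. As in Section~\ref{prelims}, let $\rho(I)$ be the dimension of the projection of $\Gamma$ to the coordinates $I$.

\textbf{Freezing a few edges.} Choose $F\subseteq E$ to minimize $|F|+L\rho(\mathcal B_F)$. Comparison with the empty set gives $|F|\le L\kappa$. Let $\Gamma'$ be the projection of $\Gamma$ to $\mathcal B_F$. Any set $J\subseteq\mathcal B_F$ lies over a set $F_J$ of at most $|J|$ edges. By minimality,
$$|J|\ge|F_J|\ge L\big(\rho(\mathcal B_F)-\rho(\mathcal B_{F\cup F_J})\big)\ge L\big(\rho(\mathcal B_F)-\rho(\mathcal B_F\setminus J)\big).$$
So by Theorem~\ref{packing}, $\Gamma'$ has disjoint information sets $I_1,\dots,I_L$. Write $|\eta|_I$ for the weight of $\eta$ on $I$. Since $\theta^L=2^{-\ell}$, H\"older's inequality gives
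\begin{equation}\label{weights}
\sum_{\eta\in\Gamma'}\theta^{|\eta|}\le\prod_{i=1}^L\Big(\sum_{\eta\in\Gamma'}\theta^{L|\eta|_{I_i}}\Big)^{1/L}=(1+2^{-\ell})^{\dim\Gamma'}<2.
\end{equation}

\textbf{Choosing the vertex bits.} The graph $([m],E\setminus F)$ has a component $P$ with more than $m/2$ vertices. Otherwise some union of components would have between $m/4$ and $m/2$ vertices, and expansion would give $|F|\ge m/4>L\kappa$. Applying expansion to the complement of $P$, we see that this complement has at most $|F|$ vertices. Therefore
$$|P\cap\supp w^*|\ge2q+r-L\kappa\ge2q+2\kappa+2.$$
Apply Lemma~\ref{zero-sum} to the corresponding columns of a generator matrix of $\Gamma$. We obtain a set $Z\subseteq P\cap\supp w^*$ of size $2q$ with $\sum_{v\in Z}\gamma_v=0$ for every $\gamma\in\Gamma$. Let $w$ be obtained from $w^*$ by changing the bits in $Z$ to zero. Then $|w|=r$.

\textbf{Choosing the flow.} Since $|Z|\equiv0\pmod q$ and $P$ is connected, there is a $\Z_q$-valued function on the arcs over $E\setminus F$ whose image under $\partial$ is $-\1_Z$. Adding it to $\phi^*$ shows that there is a $\phi$ such that
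\begin{itemize}
\item $\phi$ agrees with $\phi^*$ on the arcs over $F$,
\item $\phi$ uses nonzero strings on all other arcs, and
\item $(w,\phi)$ is balanced.
\end{itemize}
Choose such a $\phi$ uniformly at random, and let $z=(w,\phi)$. We always have $f(z)=0$. If $\gamma\in\Gamma$ projects to $\eta\in\Gamma'$, then our choice of $Z$ gives $\gamma\cdot(z+z^*)=\eta\cdot\phi+\eta\cdot\phi^*$. By Lemma~\ref{bias} and \eqref{weights},
$$\Pr[z\in z^*+\Gamma^\perp]=\frac1{|\Gamma'|}\sum_{\eta\in\Gamma'}\E(-1)^{\eta\cdot\phi+\eta\cdot\phi^*}\ge\frac1{|\Gamma'|}\Big(1-\sum_{\eta\in\Gamma'\setminus\{0\}}\theta^{|\eta|}\Big)>0.\qedhere$$
\end{proof}

\subsection{Completing the proof}

\begin{proof}[Proof of Theorem~\ref{size}]
The upper bound is Lemma~\ref{flow-protocol}. For the lower bound we sample a hard input. First choose $w$ uniformly among the strings of weight $2q+r$. Then choose $\phi$ uniformly among the $\Z_q$-valued solutions of \eqref{balance}; solutions exist because the graph is connected.

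Let $W\subseteq f^{-1}(1)$ be an affine subspace which contains a hard input. It is a coset of $\Gamma^\perp$ for some $\Gamma$, and $\dim\Gamma>\kappa$ by Proposition~\ref{hard}. Let $\Gamma'$ be the projection of $\Gamma$ to the arc coordinates. There are two cases.
\begin{itemize}
\item Suppose that $\dim\Gamma'\ge\kappa/2$. Once $w$ is fixed, membership in $W$ prescribes $\eta\cdot\phi$ for all $\eta\in\Gamma'$. Let $I$ be an information set of $\Gamma'$. Lemma~\ref{bias}, with $F=\emptyset$, gives
$$\Pr[(w,\phi)\in W]\le\E_{\eta\in\Gamma'}\theta^{|\eta|_I}=\Big(\frac{1+\theta}2\Big)^{\dim\Gamma'}\le2^{-\Omega(\kappa/\ell)}.$$
\item Otherwise $\Gamma$ contains more than $\kappa/2$ independent forms which involve only $w$. By \eqref{binomial},
$$\Pr[(w,\phi)\in W]\le(m+1)\,4^\ell\,2^{-\kappa/2}.$$
\end{itemize}
So at least $2^{\Omega(\kappa/\ell)}=2^{\Omega(\sqrt n/(\log n)^3)}$ subspaces are needed to cover the hard inputs.
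\end{proof}

\section{Proof of Theorem~\ref{popular}, and spread singular vectors}\label{sec:popular}

\subsection{Obtaining two spread functions}

Let $M:\F_2^n\times\F_2^n\to[0,1]$. For cosets $U,U'$ of the same linear subspace, define
$$\sigma(U,U'):=\max\Big\{\E_{x\in U,\,y\in U'}M(x,y)g(x)h(y)\;:\;\E_Ug^2=\E_{U'}h^2=1\Big\}.$$
Note that $\sigma(U,U')\le1$.

\begin{lem}[Spread singular vectors]\label{singular}
Suppose that $\E M\ge2^{-d}$, and let $\eps\in(0,1]$ and $r\ge1$. There are cosets $U,U'$ of a subspace $V$ of codimension at most $2rd/\eps$, and functions $g:U\to[0,2^d]$ and $h:U'\to[0,2^d]$, such that
\begin{enumerate}
\item $\E g^2=\E h^2=1$ and $\E_{x\in U,\,y\in U'}M(x,y)g(x)h(y)\ge2^{-d}$,
\item $g$ vanishes on the zero rows of $M$, and $h$ vanishes on the zero columns of $M$, and
\item $g^2$ and $h^2$ are both $(1+\eps,r)$-spread.
\end{enumerate}
\end{lem}

\begin{proof}
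Let $\lambda:=\eps/(2r)$. Choose a subspace $V$ and two of its cosets $U,U'$ to maximize
$$2^{-\lambda\codim V}\sigma(U,U'),$$
and write $\sigma=\sigma(U,U')$. The choice $V=\F_2^n$ gives a value of at least $2^{-d}$. So $\sigma\ge2^{-d}$ and $\codim V\le d/\lambda$.

Let $g,h$ attain the maximum in the definition of $\sigma$. Since $M\ge0$, we may take them to be nonnegative. They are singular vectors, so
$$\sigma g(x)=\E_{y\in U'}M(x,y)h(y),\qquad\sigma h(y)=\E_{x\in U}M(x,y)g(x).$$
This gives the second property, as well as the bounds $g,h\le1/\sigma\le2^d$.

For the third property, let $W\subseteq U$ be a coset of a subspace $V'$ of codimension at most $r$ in $V$. Let $W'$ be a uniformly random coset of $V'$ inside $U'$. By maximality, $\sigma(W,W')\le2^{\lambda r}\sigma$ for every choice of $W'$. Therefore
\begin{align*}
\sigma\E_Wg^2&=\E_{W'}\;\E_{x\in W,\,y\in W'}M(x,y)g(x)h(y)\\
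&\le2^{\lambda r}\sigma\Big(\E_Wg^2\Big)^{1/2}\E_{W'}\Big(\E_{y\in W'}h(y)^2\Big)^{1/2}\\
&\le2^{\lambda r}\sigma\Big(\E_Wg^2\Big)^{1/2},
\end{align*}
where the last step is Jensen's inequality. Hence $\E_Wg^2\le2^{2\lambda r}=2^\eps\le1+\eps$. The argument for $h$ is the same.
\end{proof}

\subsection{From functions to sets}

Theorem~\ref{km} is stated for sets, so we round the functions at random in a larger space.

\begin{lem}[Rounding]\label{rounding}
Let $V$ be a finite vector space over $\F_2$, and let $\eps\in(0,1]$. Suppose that $F:V\to[0,4^d]$ has mean $1$ and is $(1+\eps/2,r)$-spread, where $r\ge1$ is an integer. Then for all large $m$ there is a set
$$\widetilde A\subseteq(\supp F)\times\F_2^m$$
which has density at least $2^{-2d-1}$ in $V\times\F_2^m$ and is $(1+\eps,r)$-spread there.
\end{lem}

\begin{proof}
Include each point $(x,u)$ in $\widetilde A$ independently with probability $4^{-d}F(x)$. An affine subspace of $V\times\F_2^m$ of codimension at most $r$ projects, with fibers of equal size, onto an affine subspace of $V$ of codimension at most $r$. So the expected density of $\widetilde A$ on it is at most $4^{-d}(1+\eps/2)$. On the whole space the expected density is $4^{-d}$.

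There are at most $2^{r(\dim V+m+1)}$ such subspaces, and each has at least $2^{m-r}$ points. For large $m$, Hoeffding's inequality and a union bound show that with positive probability all of these densities are within $4^{-d}\eps/8$ of their expectations. The lemma follows, since $1+5\eps/8\le(1+\eps)(1-\eps/8)$.
\end{proof}

\subsection{Completing the proof}

\begin{proof}[Proof of Theorem~\ref{popular}]
Let $d':=2d+1$ and $r:=\lceil C_0(d')^8\rceil$. Apply Lemma~\ref{singular} with $\eps=\eps_0/2$ to
$$M(x,y):=\1_A(x)\,\1_B(y)\,\1_C(x+y+z),$$
which has mean at least $2^{-d}$. We obtain cosets $U,U'$ of a subspace $V$ of codimension $O(d^9)$, and functions $g,h$ supported on $A\cap U$ and $B\cap U'$.

Let $\delta$ be the density of $C':=(C+z)\cap(U+U')$ in the coset $U+U'$. By Cauchy--Schwarz,
$$2^{-d}\le\E_{x,y}\1_{C'}(x+y)g(x)h(y)\le\Big(\E_{x,y}\1_{C'}(x+y)g(x)^2\Big)^{1/2}\Big(\E_{x,y}\1_{C'}(x+y)h(y)^2\Big)^{1/2}=\delta,$$
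where $x\in U$ and $y\in U'$ are uniform.

Fix $x_0\in U$ and $y_0\in U'$. Apply Lemma~\ref{rounding}, with $\eps=\eps_0$ and a common value of $m$, to the functions $g(x_0+\cdot)^2$ and $h(y_0+\cdot)^2$ on $V$. This gives two $(1+\eps_0,r)$-spread sets $\widetilde A,\widetilde B\subseteq V\times\F_2^m$ of density at least $2^{-d'}$. The set $\widetilde C:=(C'+x_0+y_0)\times\F_2^m$ has density $\delta\ge2^{-d'}$ in the same space. By Theorem~\ref{km},
$$\widetilde A+\widetilde B+\widetilde C=V\times\F_2^m.$$
Projecting to the first factor, we conclude that
$$V\subseteq(A+x_0)+(B+y_0)+(C+z+x_0+y_0)=A+B+C+z.\qedhere$$
\end{proof}

\appendix

\section{Comparison with earlier techniques}\label{comparison}

\textbf{Deterministic lifting.} A deterministic protocol partitions the inputs into rectangles. This makes the Fourier transform of $f$ sparse, and the proof in \cite{hhl} depends on that sparsity. A nondeterministic protocol gives only a cover, which places no such restriction on the Fourier transform.

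\textbf{Ranks in two characteristics.} The set system and the matrix $M$ in Section~\ref{sec:width} are those of Frankl and Wilson \cite{fw}. The idea of pairing low-rank matrices over two fields, with complementary zero patterns, appears in the work of Alon \cite{alon} and Grolmusz \cite{grolmusz}. The closest precedent is due to Lubetzky and Stav \cite{ls}, who used it to separate nonlinear index codes from binary linear ones. What we add is the signed-sum function, its protocol, and the passage from a certificate at $0$ to a matrix with a prescribed zero pattern.

\textbf{Niveau sets and flows.} The rectangles in Lemma~\ref{flow-protocol} are products of Hamming balls, as in the constructions of K\v{r}\'{\i}\v{z} \cite{kriz} and Ruzsa \cite{ruzsa}. Making a partial function total by attaching a proof of its promise is familiar from the cheat sheets of Aaronson, Ben-David, and Kothari \cite{abk}. Flow equations on expanders, modulo a number coprime to the characteristic, were used for lower bounds in proof complexity by Buss, Grigoriev, Impagliazzo, and Pitassi \cite{bgip}. The Cauchy--Schwarz step in Lemma~\ref{bias} follows the analysis of leakage-resilient secret sharing by Benhamouda, Degwekar, Ishai, and Rabin \cite{bdir}.

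\textbf{Subspaces through a given point.} One can approach Theorem~\ref{popular} by applying almost-periodicity \cite{cs,sanders} directly to $\1_A*\1_B*\1_C$. The additive error must then be smaller than $2^{-d}$, and the resulting codimension is exponential in $d$. Our polynomial bound rests on Theorem~\ref{km}, and we have not tried to optimize its exponent. The need to make two objects spread at once also arises in \cite{afklm} and \cite{jllos}, where it is met by recursive decompositions. Lemma~\ref{singular} replaces such a decomposition with a single maximization.

\end{document}
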